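\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amssymb,mathrsfs}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\D}{\mathscr{D}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Ps}{\mathscr{P}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\Ln}{\mathscr{L}_{\mathrm{nor}}}
\newcommand{\La}{\mathscr{L}_{\mathrm{ab}}}
\newtheorem{teor}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\title[The wave trace of rank two sub-Laplacians]{The wave trace of Martinet and other rank two sub-Laplacians}
\author{Claude}
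\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the wave trace of sub-Laplacians of rank two on closed manifolds, including the Martinet, Engel and $(2,3,5)$ cases with arbitrary metrics. Singularities can travel along abnormal geodesics at a continuum of speeds. We prove that the Poisson relation nevertheless holds for all times, under a condition on the closed abnormal extremals which is satisfied by every real-analytic Martinet distribution. For a generic plane field on a closed three-manifold, tangency points included, only normal geodesics contribute and the Duistermaat--Guillemin trace formula holds. In particular, the wave trace can be smooth at the length of a closed strictly abnormal geodesic.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected manifold of dimension $n\geq3$ with a smooth positive density, and let $\D\subset TM$ be an oriented, bracket generating distribution of rank two with a smooth metric $g$. The associated sub-Laplacian is written in a local orthonormal frame as
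$$
\Delta=\mathcal X_1^*\mathcal X_1+\mathcal X_2^*\mathcal X_2 .
$$
Its eigenvalues $\lambda_0^2\leq\lambda_1^2\leq\cdots$ have a counting function of polynomial growth. This article concerns the singularities of the \emph{wave trace}
$$
\mathcal W(t):=\sum_{j\geq0}e^{-it\lambda_j}\in\mathscr S'(\R).
$$

On a Riemannian manifold, the positive singular times of $\mathcal W$ are lengths of closed geodesics. This is the Poisson relation of Chazarain \cite{Ch} and Duistermaat--Guillemin \cite{DG}, preceded by \cite{CdV73}. In sub-Riemannian geometry there are also \emph{abnormal} geodesics, which need not be projections of the geodesic flow. Montgomery found the first minimizing examples in Martinet geometry \cite{Mo94} and showed that they influence the spectrum \cite{Mo95}. It is then natural to ask whether the Poisson relation survives, and whether abnormal lengths appear in it.

For contact three-manifolds, which have no abnormal geodesics, the trace formula is due to Melrose \cite{Me84}; see also \cite{CdV23}. Savale \cite{Sa} proved the Poisson relation on quasi-contact four-manifolds, for times smaller than the length of the shortest closed abnormal curve. For a general sub-Laplacian, Melrose \cite{Me86} and Letrouit \cite{Le} showed that singularities follow either the geodesic flow or abnormal extremals, the latter at speed at most one. This gives no control on the trace, because a singularity may stand still or retrace its path. For the flat Martinet operator
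\begin{equation}\label{e:flat}
-\partial_x^2-(\partial_y+x^2\partial_z)^2,
\end{equation}
Colin de Verdi\`ere and Letrouit \cite{CL} showed that a whole interval of speeds does occur. Arnaiz \cite{Ar} obtained the corresponding abnormal drift for quantum limits. One could therefore expect a closed abnormal geodesic to produce a half-line of singular times. Heat trace asymptotics in the Martinet case are given in \cite{CHT}, but we know of no Poisson relation in the literature for general Martinet or Engel metrics.

We show that this continuum of singularities cancels in the trace. The reason can be seen on \eqref{e:flat}. If $\varphi_k$ is a normalized eigenfunction of $-\partial_x^2+(\eta+x^2\zeta)^2$ with eigenvalue $E_k(\eta,\zeta)$, the virial identity gives $\zeta\partial_\zeta E_k=\|\varphi_k'\|^2>0$. So, besides the drift along abnormal curves studied in \cite{Ar,CL}, there is a drift across them, and it never vanishes. At energy $\lambda^2$ and for $\zeta\sim\lambda^3$, it moves a wave by about $\lambda^{-2}$ in unit time. This is invisible on wave front sets, but it is much larger than the wavelength $\lambda^{-3}$. A classical counterpart of this drift is used in \cite{BT}.

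\subsection{Abnormal extremals}

Let $\theta$ be the Liouville form of $T^*M$, let $\E$ be the Euler field, and let $\vec f=\{f,\cdot\}$ denote the Hamiltonian field of $f$. Let $p_i$ be the fibrewise linear function defined by $\mathcal X_i$, so that $H=p_1^2+p_2^2$ is the symbol of $\Delta$. We denote by $\Ln$ the set of positive periods of the flow of $H/2$ on $H^{-1}(1)$. These are the lengths of the closed \emph{normal} geodesics. Set
\begin{gather*}
b:=\{p_1,p_2\},\qquad b_i:=\{p_i,b\},\\
\Sigma:=H^{-1}(0)\setminus0,\qquad \Sigma':=\Sigma\cap\{b=0\},\qquad\Sigma'':=\Sigma'\cap\{b_1=b_2=0\}.
\end{gather*}
The field $\mathcal C:=b_1\vec p_2-b_2\vec p_1$ is tangent to the manifold $\Sigma'\setminus\Sigma''$. We call its orbits \emph{abnormal extremals}. Their projections to $M$ are locally length minimizing \cite{LS}. We denote by $\La$ the set of lengths of the closed abnormal extremals, iterates included.

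When $n=3$, write locally $\D=\ker\alpha$. Then $\Sigma'$ is the part of $\Sigma$ above the \emph{Martinet surface} $\mathscr S=\{\alpha\wedge d\alpha=0\}$. The set $\Sigma''$ lies above the \emph{tangency points}, where $\D=T\mathscr S$, and extremals project to the leaves of the line field $\D\cap T\mathscr S$. Throughout the article we assume one of the following.
\begin{itemize}
\item[(A)] Brackets of length at most three span $TM$, that is, $\Sigma''=\emptyset$.
\item[(B)] $n=3$, the form $\alpha\wedge d\alpha$ vanishes transversally, the zeros of $\alpha|_{T\mathscr S}$ are non-degenerate, and no leaf goes from a saddle to a saddle (possibly the same one).
\end{itemize}
Assumption (A) covers the contact, Martinet, Engel and $(2,3,5)$ distributions.

\begin{definition}
A closed abnormal extremal $\Gamma$ is \emph{tame} if $\mathcal C$ has a smooth first integral $\phi$, defined near $\Gamma$ in $\Sigma'$, such that $d\phi=\theta|_{T\Sigma'}$ at the points of $\Gamma$.
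\end{definition}

This condition does not depend on $g$. By Lemma \ref{l:tame} below, $\Gamma$ is tame if its Poincar\'e map has finite order. If $n=3$, a closed leaf whose return map $F$ satisfies $|F'(0)|\neq1$ carries no closed extremal. A closed extremal is tame unless $F-\mathrm{id}$ is flat at $0$ without vanishing near $0$.

\subsection{Main results}

\subsubsection{The Poisson relation}

\begin{teor}\label{t:poisson}
Assume {\rm(A)} or {\rm(B)}, and that every closed abnormal extremal is tame. Then, for every metric and every density,
$$
\operatorname{sing\,supp}\mathcal W\subset\{0\}\cup\pm\Ln\cup\pm\La .
$$
\end{teor}

\begin{remark}
The theorem applies to every real-analytic Martinet distribution, with any smooth metric. It also applies to the circle bundles of \cite{Mo95}, given by a magnetic field vanishing transversally on a closed oriented surface. For the version of \eqref{e:flat} on $(\R/2\pi\mathbb Z)^3$ proposed in \cite{Ar}, with $\sin^2(x/2)$ in place of $x^2$, all abnormal extremals are closed and $\La=2\pi\mathbb N^*$.
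\end{remark}

\subsubsection{The trace formula}
We write $\mathcal F\varphi(\sigma)=\int\varphi(t)e^{-it\sigma}dt$.

\begin{teor}\label{t:trace}
Assume {\rm(A)} or {\rm(B)}, and that there is no closed abnormal extremal. Then $\Ln$ is closed in $\R$, and $\mathcal W$ is smooth outside $\{0\}\cup\pm\Ln$. Let $T\in\Ln$, and suppose that every closed orbit $\gamma\subset H^{-1}(1)$ of period $T$ is non-degenerate. Then there are finitely many such orbits and, for $\varphi\in\mathcal C_c^\infty(\R)$ supported close to $T$ and $\lambda\to+\infty$,
$$
\sum_j\mathcal F\varphi(\lambda_j-\lambda)=\varphi(T)\,e^{i\lambda T}\sum_\gamma\frac{i^{m_\gamma}\,T^\sharp_\gamma}{|\det(I-\Pi_\gamma)|^{1/2}}+\mathcal O(\lambda^{-1}).
$$
Here $T_\gamma^\sharp$ is the primitive period, $\Pi_\gamma$ the linearized Poincar\'e map and $m_\gamma$ a Maslov index.
\end{teor}

\subsubsection{Generic plane fields}

\begin{teor}\label{t:generic}
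On a closed three-manifold, the hypotheses of Theorem \ref{t:trace} on $\D$ hold for a $\mathcal C^\infty$-residual set of oriented plane fields. For such a plane field, the conclusions of Theorem \ref{t:trace} hold for every metric and every density.
\end{teor}

Closed abnormal geodesics are not excluded here, since hyperbolic closed leaves persist under perturbation. They are typically not heard by the wave trace.

\begin{cor}\label{c:inaudible}
In the setting of Theorem \ref{t:trace} with $n=3$, let $\gamma\subset\mathscr S$ be a closed leaf of length $L$ which is not a normal geodesic. Let $f\geq0$ be smooth and vanish exactly on $\gamma$. For almost every $s\in\R$, the wave trace of $e^{sf}g$ is smooth near every non-zero multiple of $L$.
\end{cor}

\begin{example}
On $(\R/2\pi\mathbb Z)^3$, take $\mathcal X_1=\partial_x$ and $\mathcal X_2=e^{\sin x}\big(\partial_y+(1-\cos x+\sin z)\partial_z\big)$. The leaves in $\{x=\pi\}$ have rotation number $\sqrt3$. In $\{x=0\}$ there are two closed leaves, both hyperbolic. They are not normal, because $\partial_xH=2H$ on $\{x=0\}$. So Corollary \ref{c:inaudible} applies.
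\end{example}

\begin{remark}
We do not decide whether $\mathcal W$ can be singular at a point of $\La\setminus\overline{\Ln}$, nor what happens in the presence of extremals which are not tame.
\end{remark}

The proofs use no parametrix near $\Sigma$. We construct an observable which increases along the quantum evolution, so that a wave cannot come back to its initial state. This belongs to the circle of ideas of Mourre's commutator method \cite{Mou}, spectral averaging \cite{CHM}, and Ivrii's microhyperbolicity \cite{Iv}, \cite[Ch.~12]{DS}. The main difficulties are at tangency points, and near closed extremals, where the natural observable increases only weakly and has to be corrected.

\subsection*{Organization of the article}
Section \ref{s:calculus} sets up a calculus with two small parameters. Section \ref{s:concentration} localizes the waves near abnormal paths and gives a criterion for their trace to be negligible. The criterion is checked in Section \ref{s:drift} away from closed extremals, and in Section \ref{s:closed} near them. Theorems \ref{t:poisson} and \ref{t:trace} are proved in Section \ref{s:proof}. Theorem \ref{t:generic} and Corollary \ref{c:inaudible} are proved in Appendix \ref{a:generic}.

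\section{Two-scale semiclassical calculus}\label{s:calculus}

The parameter $h$ measures the energy, and $\hbar$ measures the full frequency. We assume $h^5\leq\hbar\leq h$, and all estimates hold as $h\to0$, uniformly in $\hbar$.

\subsection{An algebra of operators}
Let $\Ps$ be the class of bounded families of $\hbar$-pseudodifferential operators of order zero \cite{Zw}. Let $\Op=\Op_\hbar$ be a quantization sending real symbols to self-adjoint operators. For $a\in\mathcal C_c^\infty(T^*M\setminus0)$ we set
$$
\widehat a:=\frac h\hbar\Op(a).
$$
Modulo $h\Ps$, the symbolic calculus gives
\begin{equation}\label{e:rules}
\frac ih[\widehat a,\widehat{a'}]=\widehat{\{a,a'\}},\qquad\frac ih[\widehat a,\Op(a')]=\Op(\{a,a'\}),\qquad\Op(a')\,\widehat a=\widehat{a'a}.
\end{equation}
Embedding $\D$ isometrically in a trivial bundle gives global horizontal fields $\mathcal Y_j$, with symbols $q_j$, such that $H=\sum q_j^2$. Put
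$$
Y_j:=-ih\mathcal Y_j,\qquad R:=(1+h^2\Delta)^{-1},\qquad P:=1-2R .
$$
Then $h^2\Delta=\sum Y_j^*Y_j$, and \eqref{e:rules} holds with $Y_j$ in the role of $\widehat{q_j}$. The operator $P$ is a bounded substitute for $h\sqrt\Delta-1$: the two agree to first order at $h^2\Delta=1$.

Let $\|u\|_l:=\|R^{-l/2}u\|$ for $l\in\mathbb Z$. The Rothschild--Stein estimates \cite{RS} state that $\|\mathcal Y_{j_1}\cdots\mathcal Y_{j_l}u\|\lesssim\|(1+\Delta)^{l/2}u\|$. Hence, for $l\geq0$, the norm $\|u\|_l$ is uniformly equivalent to $\sum_{|J|\leq l}\|Y_Ju\|$. An operator is \emph{negligible} if it is $\mathcal O(h^\infty)$ from $\|\cdot\|_{-l}$ to $\|\cdot\|_l$ for all $l$. It is then $\mathcal O(h^\infty)$ in trace norm. We write $\equiv$ for equality modulo negligible operators.

Give the orders $0$, $1$, $-2$ to the elements of $\Ps$, to the $Y_j$, and to $R$. Let $\B^d$ consist of the finite sums of products of these with total order at most $d$, modulo negligible operators. Since $[Y_j,\Ps]\subset h\Ps$, the elements of $\B^d$ are uniformly bounded from $\|\cdot\|_l$ to $\|\cdot\|_{l-d}$; for negative indices this follows by duality. We call $Z\in\B^0$ \emph{slow} if
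$$
[Z,\B^d]\subset h\B^d\quad\text{for all }d.
$$
Slow operators form a $*$-algebra. It contains $\Ps$, because $[Z,R]=-R[Z,h^2\Delta]R$. Commuting repeatedly with a cut-off, we see that every $W\in\B^d$ is pseudolocal:
\begin{equation}\label{e:pseudolocal}
(1-\Op(\chi))\,W\Op(a)\equiv0\quad\text{if }\chi=1\text{ near the compact set }\supp a .
\end{equation}
We say that $W$ is \emph{localized in} an open set $\Omega$ if $W\equiv\Op(\chi)W\Op(\chi)$ for some $\chi\in\mathcal C_c^\infty(\Omega)$. It \emph{vanishes near} a compact set if $W\Op(\chi)\equiv0\equiv\Op(\chi)W$ for some $\chi$ equal to one near that set.

\begin{definition}
A real smooth function $\Phi$ is \emph{admissible} on an open set $\Omega\subset T^*M\setminus0$ if $\vec\Phi$ is tangent to $\Sigma\cap\Omega$.
\end{definition}

\begin{lemma}\label{l:calculus}
Let $\Phi\in\mathcal C_c^\infty(T^*M\setminus0)$ be admissible on $\Omega$, let $Z$ be slow, and let $A=\widehat\Phi+Z$. If $W\in\B^d$ is localized in $\Omega$, then $h^{-1}[A,W]$ belongs to $\B^d$ and is localized in $\Omega$.

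For $f\in\mathcal C_c^\infty(\R)$, the operator $f(P)$ satisfies \eqref{e:pseudolocal} and $\|\ad_Z^lf(P)\|=\mathcal O(h^l)$. For $a,a'\in\mathcal C_c^\infty(\Omega)$, the operator $\ad_A^l\big(\Op(a')f(P)\Op(a)\big)$ has norm $\mathcal O(h^l)$ and trace norm $\mathcal O(h^l\hbar^{-n})$.
\end{lemma}

\begin{proof}
Write $W\equiv\Op(\chi)W\Op(\chi)$ and apply the Leibniz rule. We have $[\widehat\Phi,\Ps]\subset h\Ps$. Next, $\{q_j,\Phi\}=a_j+a_j'$, where $a_j$ vanishes on $\Sigma$ and $a_j'$ vanishes near $\supp\chi$. The symbol $a_j$ is a combination of the $q_i$, so $\widehat{a_j}\in\B^1$. The terms containing $\widehat{a_j'}$ are negligible by \eqref{e:pseudolocal}. This handles the factors $Y_j$, and therefore the factors $R$.

The resolvent $(P-z)^{-1}$ is bounded by $|\operatorname{Im}z|^{-1}$ for each norm $\|\cdot\|_l$, and its commutator with $A$ is $-(P-z)^{-1}[A,P](P-z)^{-1}$. So it may be allowed as a further factor of order zero, at the cost of a power of $|\operatorname{Im}z|$ in each estimate. The Helffer--Sj\"ostrand formula \cite{DS} then gives the claims on $f(P)$. For the trace norm, note that every term contains a compactly microlocalized element of $\Ps$.
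\end{proof}

\subsection{Test sequences}
A \emph{test sequence} is a sequence of unit vectors $u_\nu$, with parameters $h_\nu\to0$ and $\hbar_\nu/h_\nu\to0$, such that $u_\nu=\mathbf 1_{|P|\leq\epsilon_\nu}u_\nu$ for some $\epsilon_\nu\to0$. It is a test sequence \emph{on} a compact set $\Gamma\subset\Sigma$ if moreover $(1-\Op(\chi))u_\nu\to0$ whenever $\chi=1$ near $\Gamma$.

A test sequence is bounded, and satisfies $2Ru_\nu-u_\nu\to0$, in every norm $\|\cdot\|_l$. If $a\in\mathcal C_c^\infty(T^*M\setminus0)$ vanishes on $\Sigma$, then $\Op(a)\in(\hbar/h)\B^1$, so
\begin{equation}\label{e:kill}
W\Op(a)W'u_\nu\to0\qquad\text{for all }W,W'\in\textstyle\bigcup_d\B^d.
\end{equation}
For a test sequence on $\Gamma$, \eqref{e:kill} holds as soon as $a$ vanishes on $\Gamma$. To see this, approximate $a$ uniformly by symbols vanishing near $\Gamma$ and use that $\Op(a)$ is slow.

\begin{lemma}\label{l:penalty}
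Let $G$ be a uniformly bounded self-adjoint family, possibly depending on further parameters. Assume that $\liminf\langle Gu_\nu,u_\nu\rangle\geq c>0$ for all test sequences on $\Gamma$ and all sequences of parameters. Then there are $K,\varepsilon>0$ and cut-offs $f_1$, $\chi$, equal to one near $0$ and near $\Gamma$, such that
$$
N:=K\big[(1-\Op(\chi))^2+\Op(\chi)(1-f_1(P))\Op(\chi)\big]
$$
satisfies $G+N\geq c/2$ for $h\leq\varepsilon$ and $\hbar\leq\varepsilon h$. The support of $\chi$ can be taken arbitrarily close to $\Gamma$. If the assumption holds for all test sequences, one can take $N=K(1-f_1(P))$.
\end{lemma}

\begin{proof}
Take $K=\nu$, and nested cut-offs $f_\nu$, $\chi_\nu$ with values in $[0,1]$ whose supports shrink to $0$ and $\Gamma$. If the claim fails, there are unit vectors with $\langle(G+N_\nu)u_\nu,u_\nu\rangle<c/2$, where $h_\nu$ and $\hbar_\nu/h_\nu$ tend to zero as fast as we wish. Since $G$ is bounded, $(1-\Op(\chi_\nu))u_\nu\to0$ and $(1-f_\nu(P))u_\nu\to0$. After normalization, $f_\nu(P)u_\nu$ is a test sequence on $\Gamma$ which contradicts the assumption. The last claim is proved in the same way.
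\end{proof}

\subsection{Non-stationary phase for operators}

\begin{lemma}\label{l:phase}
Let $\mathsf P$, $N$ and $A(\tau)$, $\tau\in[0,1]$, be bounded self-adjoint operators, with $A$ of class $\mathcal C^1$ in $\tau$. Assume that $\|\ad_{A(\tau)}^lX\|\leq C_lh^l$ for all $l\geq0$ and $X\in\{\mathsf P,N,\partial_\tau A(\tau)\}$, and that
$$
\frac ih[\mathsf P,A]+\partial_\tau A+N\geq c>0.
$$
Set $V_s:=e^{isA(1)/h}e^{-i(\mathsf P-sN)/h}e^{-isA(0)/h}$. There are $s_0>0$ and constants $C_l'$, depending only on $c$ and the $C_j$, such that every smooth family $B(s)$ supported in $(-s_0,s_0)$ satisfies
$$
\Big\|\int V_sB(s)\,ds\Big\|\leq C_l'\,h^l\max_{j\leq l+1}\sup_s\|\partial_s^jB(s)\|,\qquad l\geq1 .
$$
The same holds with the trace norm on both sides.
\end{lemma}

\begin{proof}
The operator $V_s$ is the time-one propagator of $ih\partial_\tau u=\mathsf P(s,\tau)u$, where
$$
\mathsf P(s,\tau)=e^{isA/h}(\mathsf P-sN)e^{-isA/h}-\int_0^se^{is'A/h}\,\partial_\tau A\,e^{-is'A/h}\,ds' .
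$$
All the $s$-derivatives of this operator are uniformly bounded for $|s|\leq1$, and $\partial_s\mathsf P(0,\tau)\leq-c$. Choose $s_0$ so that $\partial_s\mathsf P\leq-c/2$ for $|s|\leq s_0$. Extend $\mathsf P$ and $B$ to $s+i\sigma$ by their Taylor polynomials of degree $l$, and let $V_{s+i\sigma}$ be the corresponding propagator.

For $0\leq\sigma\leq\sigma_l$ we have $\operatorname{Im}\mathsf P\leq-c\sigma/4$. So the propagator from $\tau'$ to $\tau\geq\tau'$ has norm at most $e^{-c\sigma(\tau-\tau')/4h}$. Moreover $\bar\partial\mathsf P$ and $\bar\partial B$ are $\mathcal O(\sigma^l)$. By Duhamel's formula,
$$
\bar\partial(VB)=\mathcal O\big(h^{-1}\sigma^le^{-c\sigma/4h}\big).
$$
Apply Stokes' formula on $[-s_0,s_0]\times[0,\sigma_l]$. The area term is $\mathcal O(h^l)$, the vertical sides give zero, and the upper side is exponentially small.
\end{proof}

\section{Concentration properties}\label{s:concentration}

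An \emph{abnormal path} is a Lipschitz curve in $\Sigma$ satisfying $\dot\rho=u_1\vec p_1+u_2\vec p_2$. Its length is $\int|u|$. Let $\Gamma_\ell(\rho)$ be the compact set of points joined to $\rho$ by an abnormal path of length at most $\ell$. The next proposition is a two-scale form of the propagation theorem of \cite{Me86,Le}.

\begin{prop}\label{p:concentration}
Let $\rho\in\Sigma$ and $T>0$, and let $\chi\in\mathcal C_c^\infty(T^*M\setminus0)$ equal one near $\Gamma_{T+1}(\rho)$. There are a neighborhood $O$ of $\rho$ and $\varepsilon>0$ such that, for $a\in\mathcal C_c^\infty(O)$, $f\in\mathcal C_c^\infty(-\varepsilon,\varepsilon)$ and $\hbar\leq\varepsilon h$,
$$
\big\|(1-\Op(\chi))\,e^{-itP/h}f(P)\Op(a)\big\|=\mathcal O(h^\infty)\quad\text{uniformly for }0\leq t\leq T.
$$
\end{prop}

\begin{proof}
Fix a dilation invariant Riemannian metric $|\cdot|_0$ on $T^*M\setminus0$. Consider the cometric $\sum_j\{q_j,\psi\}^2+\delta|d\psi|_0^2$, and let $d_\delta$ be the distance of the metric that it induces on $\Sigma$. A curve in $\Sigma$ of length at most $T+1$ for this metric can be parametrized on $[0,1]$ so that
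$$
\dot\rho=\sum_ju_j\vec q_j+\mathcal O(\sqrt\delta),\qquad|u|\leq T+1.
$$
By Ascoli's theorem and weak compactness of the controls, such curves issued from $\rho$ accumulate, as $\delta\to0$, only on abnormal paths of length at most $T+1$. Hence, for small $\delta$, we have $\chi=1$ near the closed $d_\delta$-ball of center $\rho$ and radius $T+1$.

Put $\ell=T+\frac12$. Smooth a truncation of $d_\delta(\rho,\cdot)$, extend it as a constant in the directions normal to $\Sigma$, and cut it off away from $\Sigma$. This gives $\psi\in\mathcal C_c^\infty$ such that
$$
\psi=\ell\text{ near }\rho,\qquad\chi=1\text{ near }\supp\psi,\qquad\sum_j\{q_j,\psi\}^2\leq1\text{ on }\Sigma .
$$
For any test sequence, \eqref{e:rules}, \eqref{e:kill} and G\aa rding's inequality give
$$
\Big\langle\frac ih[P,\Op(\psi)]u_\nu,u_\nu\Big\rangle=\re\sum_j\big\langle\Op(\{q_j,\psi\})u_\nu,Y_ju_\nu\big\rangle+o(1)\geq-1-o(1).
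$$
Take $\mathsf P=tP$ and $A(\tau)=\Op(\psi)-\ell(1-\tau)$. Since $\ell-t\geq\frac12$, Lemma \ref{l:penalty} provides $N=K(1-f_1(P))$ for which Lemma \ref{l:phase} applies.

Let $B=f(P)\Op(a)$, with $f_1=1$ on $\supp f$ and $\psi=\ell$ near $\supp a$. Then $NB=0$, $A(0)B\equiv0$ and $(1-\Op(\chi))A(1)\equiv0$. Consequently
$$
(1-\Op(\chi))\,V_sB=(1-\Op(\chi))\,e^{-itP/h}B+\mathcal O(h^\infty),\qquad|s|\leq s_0.
$$
We conclude by integrating against a bump function in $s$.
\end{proof}

We can now state the criterion for a negligible trace. Let $\Gamma\subset\Sigma$ be compact and let $A$ be as in Lemma \ref{l:calculus}, with $\Omega\supset\Gamma$. Fix a real $\chi_1\in\mathcal C_c^\infty(\Omega)$ equal to one near $\Gamma$, and set
$$
\dot A:=\Op(\chi_1)\,\frac i{2h}[h^2\Delta,A]\Op(\chi_1)\in\B^2 .
$$

\begin{prop}\label{p:criterion}
Let $\rho\in\Sigma$, let $I\subset(0,T]$ be compact, and let $\Gamma\subset\Sigma$ be a compact set containing $\Gamma_{T+1}(\rho)$. Suppose that $A(\tau)=\widehat\Phi+Z(\tau)$ has the following properties, uniformly for $\tau\in[0,1]$ and $t\in I$, where $Z$ may depend on $t$.
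\begin{enumerate}
\item $\Phi$ is admissible on a neighborhood $\Omega$ of $\Gamma$, and $Z(\tau)$ is slow and self-adjoint.
\item $\partial_\tau Z$ is a constant plus an element of $\B^0$ localized in $\Omega$.
\item $Z(0)$ and $Z(1)$ vanish near $\rho$.
\item $\liminf\langle(t\dot A+\partial_\tau A)u_\nu,u_\nu\rangle\geq c>0$ for all test sequences on $\Gamma$.
\end{enumerate}
Then there are a neighborhood $O$ of $\rho$ and $\varepsilon>0$ such that
\begin{equation}\label{e:negligible}
\Tr\big(e^{-itP/h}f(P)\Op(a)\big)=\mathcal O(h^\infty)
\end{equation}
for $f\in\mathcal C_c^\infty(-\varepsilon,\varepsilon)$, uniformly for $t\in I$, $\hbar\leq\varepsilon h$, and $a$ bounded in $\mathcal C_c^\infty(O)$.
\end{prop}

\begin{proof}
Let $\tilde P=\Op(\chi_1)P\Op(\chi_1)$. The operator $\frac ih[\tilde P,A]-4R\dot AR$ belongs to $\B^0$ and vanishes near $\Gamma$. So Lemma \ref{l:penalty} applies to $G=\frac ih[t\tilde P,A]+\partial_\tau A$. It gives $N$, and we may assume that $\chi_1=1$ near $\supp\chi$. By Lemma \ref{l:calculus}, the hypotheses of Lemma \ref{l:phase} hold with $\mathsf P=t\tilde P$.

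Let $B=f(P)\Op(a)$. If $O$ and $\varepsilon$ are small, Proposition \ref{p:concentration} and \eqref{e:pseudolocal} show that $Ne^{-it'P/h}B$ and $(\tilde P-P)e^{-it'P/h}B$ are $\mathcal O(h^\infty)$ for $0\leq t'\leq T$. By Duhamel's formula,
$$
e^{-itP/h}B=e^{-i(t\tilde P-sN)/h}B+\mathcal O(h^\infty).
$$
This holds in trace norm too, since $B\equiv\Op(a')B\Op(a')$ for a cut-off $a'\in\mathcal C_c^\infty(O)$. By cyclicity of the trace, for $|s|\leq s_0$,
$$
\Tr(e^{-itP/h}B)=\Tr(V_sB_s)+\mathcal O(h^\infty),\qquad B_s:=e^{isA(0)/h}Be^{-isA(1)/h}.
$$
Shrink $O$ so that $Z(0)$ and $Z(1)$ vanish near $\overline O\subset\Omega$. Up to unitary factors and negligible terms, $\partial_s^lB_s$ is then $(\frac ih\ad_{\widehat\Phi})^lB$. Its trace norm is $\mathcal O(h^{-5n})$ for every $l$. Integrating against a bump function in $s$ and using Lemma \ref{l:phase} gives \eqref{e:negligible}.
\end{proof}

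\section{Transverse drift}\label{s:drift}

This section constructs the admissible functions that we need. From now on a \emph{frame} is a pair $(p_1,p_2)$ obtained locally from an oriented orthonormal frame of $\D$ by a rotation, whose angle may depend on the point of $T^*M$. The restriction $b|_\Sigma$ does not depend on the frame, and $(b_1,b_2)|_{\Sigma'}$ rotates with it. Under (A) or (B), $b$ is a defining function of $\Sigma'$ in $\Sigma$.

\subsection{Admissible functions}
For an admissible $\Phi$, put $v:=-\vec\Phi$. Then $\iota_vd\theta=d\Phi$, and
$$
vp_i=\{p_i,\Phi\}=\sum_jc_{ij}p_j,\qquad\tfrac12\{H,\Phi\}=\sum_{i,j}c_{ij}p_ip_j,
$$
with a matrix $c$ which is uniquely determined on $\Sigma$. We say that $\Phi$ is \emph{expanding} at a point of $\Sigma$ if $c+c^{\mathsf T}>0$ there. This does not depend on the frame. Since $v$ is a derivation of the Poisson bracket,
\begin{equation}\label{e:weights}
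vb=(\tr c)\,b\mod(p_1,p_2),\qquad vb_i=\sum_jc_{ij}b_j+(\tr c)\,b_i\mod(p_1,p_2,b).
\end{equation}
In particular $v$ is tangent to $\Sigma'$.

If a function $\tilde\phi$ satisfies $\{p_i,\tilde\phi\}=a_ib$ on $\Sigma$, then
\begin{equation}\label{e:extension}
\Phi=\tilde\phi-a_1p_2+a_2p_1
\end{equation}
is admissible. This formula is global if $(a_1,a_2)$ is extended off $\Sigma$ as a section of the pull-back of $\D$. We use it in two ways.

First, for any function $k$ and $j\in\{2,3\}$, we get an admissible function
\begin{equation}\label{e:correctors}
\Phi_{k,j}:=\tfrac1jkb^j-a_1p_2+a_2p_1,\qquad a_i=kb^{j-2}b_i+\tfrac1jb^{j-1}\{p_i,k\}.
\end{equation}

Second, \emph{every first integral $\phi$ of $\mathcal C$ on an open subset of $\Sigma'$ has an admissible extension}. Indeed, any extension $\tilde\phi$ satisfies $b_1\{p_2,\tilde\phi\}=b_2\{p_1,\tilde\phi\}$ on $\Sigma'$. Hence $\{p_i,\tilde\phi\}=kb_i$ on $\Sigma'$ with $k$ smooth. Near $\Sigma''$ this uses that $b_1,b_2$ are part of a coordinate system of $\Sigma'$, which is the non-degeneracy in (B). Then \eqref{e:extension} applies to $\tilde\phi-kb$.

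Near $\Sigma'\setminus\Sigma''$ we use the \emph{adapted frame}, homogeneous of degree one, for which $b_2=0$ and $b_1>0$ on $\Sigma'$. The extremals, parametrized by arc length $y$, are then the integral curves of $\vec p_2$. A prime denotes $\partial_y$.

\begin{lemma}\label{l:arc}
Let $\Phi$ be admissible near an arc of an extremal.
\begin{enumerate}
\item If $d\Phi=\theta$ on $T\Sigma'$ at one point of the arc, then $v=\E-m\vec p_2$ along the arc, for some function $m(y)$.
\item If $v=\kappa\E-m\vec p_2$ along the arc, then $\kappa$ is constant, and on the arc
\begin{equation}\label{e:c}
c_{21}=0,\qquad c_{22}=m',\qquad2c_{11}=\kappa-m'-m\,b_1'/b_1.
\end{equation}
\item Adding $\Phi_{k,2}$ to $\Phi$ changes $m$ to $m-kb_1$. Adding $\Phi_{k,3}$ leaves $v|_{\Sigma'}$ unchanged and changes $c_{12}$ to $c_{12}-kb_1^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The symplectic orthogonal of $T\Sigma'$ is spanned by $\vec p_1,\vec p_2,\vec b$, so the kernel of $d\theta|_{T\Sigma'}$ is $\R\vec p_2$. On $\Sigma'$, both $\theta$ and $d\Phi$ are invariant under the flow of $\vec p_2$. They therefore agree along the arc. As $\iota_\E d\theta=\theta$, the vector $v-\E$ lies in the kernel.

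(2) On $\Sigma$ we have $[v,\vec p_2]=c_{21}\vec p_1+c_{22}\vec p_2$. Since $[\E,\vec p_2]=0$, this bracket also equals $-\kappa'\E+m'\vec p_2$ along the arc. The formula for $c_{11}$ follows from \eqref{e:weights}, because $vb_1=\kappa b_1-mb_1'$.

(3) On $\Sigma'$ we have $-\vec\Phi_{k,j}=a_1\vec p_2-a_2\vec p_1$. Moreover $\{p_1,\Phi_{k,j}\}=\{p_1,a_2\}p_1-\{p_1,a_1\}p_2$. It remains to insert \eqref{e:correctors}.
\end{proof}

Thus $m$ and $c_{12}$ can be prescribed freely along an extremal.

\subsection{Tangency points}

\begin{lemma}\label{l:tangency}
Assume {\rm(B)} and let $\rho_0\in\Sigma''$. There is $\Phi$, admissible near $\rho_0$, with $v=\E$ and $c=\frac14I$ at $\rho_0$. The underlying tangency point is a saddle or a focus. Near $\rho_0$, the set $\Sigma'\cap\{\Phi=0\}$ is the cone above the separatrices in the first case, and above the point itself in the second. Moreover $d(\Phi|_{\Sigma'})\neq0$ on this set outside $\Sigma''$.
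\end{lemma}

\begin{proof}
\emph{Step 1: a first integral.} Write $d\alpha=\beta\wedge\alpha+\mathbf b\,\omega$, where $\omega$ restricts to an area form on $\D$ and $\mathbf b$ is a defining function of $\mathscr S$. Differentiating at the tangency point gives $d\beta\wedge\alpha=-d\mathbf b\wedge\omega\neq0$. So the restrictions to $\mathscr S$ satisfy
\begin{equation}\label{e:focal}
d\alpha_{\mathscr S}=\beta_{\mathscr S}\wedge\alpha_{\mathscr S},\qquad d\beta_{\mathscr S}(0)\neq0.
\end{equation}
In particular $d\alpha_{\mathscr S}(0)=0$, so the dual vector field has a traceless, invertible linear part. Multiply $\alpha$ by a non-vanishing function and choose Poincar\'e--Dulac coordinates $(x_1,x_2)$ on $\mathscr S$. Modulo flat terms,
\begin{equation}\label{e:normalform}
\alpha_{\mathscr S}=d\varrho-a(\varrho)(x_1dx_2-x_2dx_1),\qquad a(0)=0,
\end{equation}
where $\varrho=x_1x_2$ or $\varrho=\frac12(x_1^2+x_2^2)$. Then $d\alpha_{\mathscr S}=-4a'(0)\varrho\,dx_1\wedge dx_2+\mathcal O(|x|^4)$. If $a'(0)$ were zero, the first identity in \eqref{e:focal} would force the $1$-jet of $\beta_{\mathscr S}$ to be a constant multiple of $d\varrho$. This contradicts the second one. Hence $a'(0)\neq0$.

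The flat terms can now be removed. For a saddle, we use Chen's theorem \cite{Chen}: formally conjugate germs of vector fields with hyperbolic linear part are smoothly conjugate. For a focus, we use Takens' theorem \cite{Ta}: a planar germ whose linear part is a rotation, and whose formal normal form has a non-zero radial term, is smoothly conjugate to a rotation invariant germ times a non-vanishing function. So we may assume that \eqref{e:normalform} holds exactly.

On $\Sigma'$ we have $\theta=\zeta\alpha_{\mathscr S}$, where $\zeta$ is the fibre coordinate. The form $\alpha_{\mathscr S}/(\varrho\,a(\varrho))$ is closed where $\varrho\neq0$. Since $\mathcal C$ annihilates $\theta$ and $d\theta$ on $\Sigma'$, the function $\zeta\varrho\,a(\varrho)$ is a first integral. So is the smooth function
$$
\phi:=\varrho\,\big|\zeta\,a(\varrho)/\varrho\big|^{1/2}.
$$
Let $\Phi$ be an admissible extension of $\phi$.

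\emph{Step 2: normalization.} By \eqref{e:weights}, $v$ is tangent to the ray $\Sigma''$, so $v(\rho_0)=\kappa\E$. Suppose that $\kappa=0$. Then $\rho_0$ is a critical point of $\Phi$, and its Hessian on $(\vec p_i,\vec p_j)$ equals $\{p_i,\{p_j,\Phi\}\}(\rho_0)=0$. But $\vec p_1,\vec p_2$ are tangent to $\Sigma'$ at $\rho_0$ and project to a basis of $T\mathscr S$, on which the Hessian of $\varrho$ is non-degenerate. Hence $\kappa\neq0$, and we rescale $\Phi$ to get $\kappa=1$.

The matrix $S=(\{p_i,b_j\})$ is symmetric by the Jacobi identity, and invertible at $\rho_0$ by (B). Taking one more bracket in \eqref{e:weights}, we get at $\rho_0$
$$
S=vS=cS+Sc^{\mathsf T}+(\tr c)S .
$$
Multiplying by $S^{-1}$ and taking traces gives $\tr c=\frac12$. It follows that $(c-\frac14I)S$ is antisymmetric. The function $\Phi_{1,2}$ is critical at $\rho_0$ and vanishes on $\Sigma'$. Its matrix
$$
c^0=\begin{pmatrix}S_{12}&-S_{11}\\S_{22}&-S_{12}\end{pmatrix}
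$$
is such that $c^0S$ is antisymmetric and non-zero. Adding a multiple of $\Phi_{1,2}$, we obtain $c(\rho_0)=\frac14I$.
\end{proof}

\subsection{Expanding functions}

\begin{prop}\label{p:expanding}
Let $\ell>0$, and let $\rho\in\Sigma$ lie on no closed abnormal extremal. There are a compact set $\Gamma\subset\Sigma$ containing $\Gamma_\ell(\rho)$ and a function $\Phi$, admissible near $\Gamma$ and expanding on $\Gamma$. The set $\Gamma$ is a point, an arc, or a union of four arcs with a common endpoint.
\end{prop}

\begin{proof}
Along an abnormal path, $0=\dot p_1=-u_2b$ and $0=\dot p_2=u_1b$. So a path which meets $\Sigma\setminus\Sigma'$ is constant. In $\Sigma'$ we have $u_1b_1+u_2b_2=0$, so a path stays on one extremal until it meets $\Sigma''$. There are three cases.

\emph{Case 1: $\rho\notin\Sigma'$.} Take $\Gamma=\{\rho\}$. Here $\Sigma$ is symplectic. Apply \eqref{e:extension} to a function with $d\tilde\phi=\theta$ at $\rho$. Then $v(\rho)=\E$, and $\tr c=1$ by \eqref{e:weights}. Adding a quadratic form in $(p_1,p_2)$ changes $c(\rho)$ by an arbitrary traceless matrix. So we can arrange $c(\rho)=\frac12I$.

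\emph{Case 2: $\Gamma_\ell(\rho)\subset\Sigma'\setminus\Sigma''$.} Then $\Gamma=\Gamma_\ell(\rho)$ is an embedded arc $\{|y|\leq\ell\}$. In a flow box around it, take a first integral with $d\phi=\theta$ at $\rho$, and an admissible extension. By Lemma \ref{l:arc} we can arrange $\kappa=1$, $m=\delta y$ and $c_{12}=0$. Then $c=\operatorname{diag}(\frac12+\mathcal O(\delta),\delta)$, which is positive for small $\delta>0$.

\emph{Case 3: $\Gamma_\ell(\rho)$ contains a point $\rho_0\in\Sigma''$.} Take $\Phi$ from Lemma \ref{l:tangency}. Admissible functions are constant along abnormal paths. So above a focus every abnormal path through $\rho_0$ is constant, and $\Gamma=\{\rho_0\}$ works.

Above a saddle, these paths follow the lifts of the four separatrices issued from $\rho_0$. By (B), the four arms are disjoint and do not return to $\Sigma''$. Let $\Gamma$ be the union of their initial arcs of length $2\ell$. Continue $\Phi|_{\Sigma'}$ along the arms as a first integral. The constructions above then give $\Phi$, admissible near $\Gamma$, with $v=\E$ and $c=\frac14I$ at $\rho_0$.

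Parametrize an arm by the distance $y>0$ from $\rho_0$. If necessary we replace $p_2$ by $-p_2$, which changes the sign of $b_1$ and does not affect Lemma \ref{l:arc}. Since $v$ is tangent to $\Sigma'\cap\{\Phi=0\}$, it has the form $\kappa\E-m\vec p_2$ on the arm. Letting $y\to0$ in Lemma \ref{l:arc}, we get $\kappa=1$, $m\to0$ and $m'\to\frac14$. By (B), $b_1$ vanishes to exactly first order at $y=0$, so $b_1'/b_1=1/y+\mathcal O(1)$.

Take $\delta$ so small that $\Phi$ is expanding and $0<m'<\frac13$ for $y\leq\delta$. Using Lemma \ref{l:arc}(3), modify $m$ on $\{y\geq\delta\}$ so that $0<m'\leq\frac13$ and $m\leq\delta$ on the whole arm. Then $0<m\leq y/3$, and \eqref{e:c} gives
$$
c_{22}>0,\qquad2c_{11}\geq1-\tfrac13-\tfrac13-\mathcal O(\delta)>0 .
$$
Finally, by adding some $\Phi_{k,3}$, multiply $c_{12}$ by a cut-off with values in $[0,1]$, equal to one for $y\leq\delta/2$ and to zero for $y\geq\delta$. The resulting function is expanding on $\Gamma$.
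\end{proof}

Suppose that $\Gamma$ is as in Proposition \ref{p:expanding} or is a closed extremal. Then there is a frame near $\Gamma$. We cut it off outside a neighborhood of $\Gamma$ and still write $\widehat p_i\in\B^1$. By \eqref{e:rules}, up to a term vanishing near $\Gamma$,
\begin{equation}\label{e:squares}
h^2\Delta\in\widehat p_1^{\,2}+\widehat p_2^{\,2}+h\Big(\Ps+\sum_j\Ps Y_j\Big).
\end{equation}
For a test sequence on $\Gamma$ and $A=\widehat\Phi$, we deduce that $\|\widehat p_1u_\nu\|^2+\|\widehat p_2u_\nu\|^2\to1$ and
\begin{equation}\label{e:virial}
\langle\dot Au_\nu,u_\nu\rangle=\re\sum_{i,j}\big\langle\Op(c_{ij})\widehat p_ju_\nu,\widehat p_iu_\nu\big\rangle+o(1).
\end{equation}
If $\Phi$ is expanding on $\Gamma$, G\aa rding's inequality and \eqref{e:kill} bound this from below by a positive constant. Proposition \ref{p:criterion} with $Z=0$ now gives the following.

\begin{cor}\label{c:open}
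If $\rho\in\Sigma$ lies on no closed abnormal extremal, then \eqref{e:negligible} holds near $\rho$ for every compact $I\subset(0,\infty)$.
\end{cor}

\section{Drift along closed extremals}\label{s:closed}

We first justify what was said on tameness in the introduction.

\begin{lemma}\label{l:tame}
A closed extremal whose Poincar\'e map has finite order is tame. Let $n=3$, and let $F$ be the return map along a closed leaf, possibly iterated. The lifts of this loop are closed if and only if $F'(0)=1$. In that case they are tame if the germ $F-\mathrm{id}$ is zero or is not flat at $0$.
\end{lemma}

\begin{proof}
The Poincar\'e map $\Pi$ of a transversal in $\Sigma'$ preserves $\theta$. It suffices to find a $\Pi$-invariant function with $d\phi=\theta$ at the fixed point. If $\Pi$ has finite order, average any function with this differential.

If $n=3$, there are coordinates on the transversal with $\theta=\zeta\,dz$ and $\Pi(z,\zeta)=(F(z),\zeta/F'(z))$. This gives the criterion for closedness and settles the case $F=\mathrm{id}$. Suppose that $F-\mathrm{id}$ vanishes to finite order $l\geq2$. By another theorem of Takens \cite{Ta}, $F$ is the time-one map of a smooth field $z^la(z)\partial_z$ with $a(0)\neq0$. Then $\zeta z^la(z)$ is invariant, and a constant multiple of $z|\zeta a(z)|^{1/l}$ has the required differential.
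\end{proof}

On a closed extremal, $c_{22}=m'$ has mean zero, so the construction of Section \ref{s:drift} cannot give an expanding function. It only detects waves with some transverse energy. The idea is that the remaining waves travel at speed exactly one, and hence do not return at a time which is not a multiple of the length.

\begin{prop}\label{p:closed}
Let $\Gamma$ be a tame closed extremal of length $L$, and let $\rho\in\Gamma$. Then \eqref{e:negligible} holds near $\rho$ for every compact $I\subset(0,\infty)\setminus L\mathbb Z$.
\end{prop}

\begin{proof}
We use the adapted frame, and put $\xi:=\widehat p_1$ and $w:=\widehat p_2$. By tameness and Lemma \ref{l:arc}, with $m=0$ and $c_{12}=0$, there is $\Phi$ admissible near $\Gamma$ such that
\begin{equation}\label{e:semi}
v=\E,\qquad c=\operatorname{diag}(\tfrac12,0)\qquad\text{on }\Gamma .
\end{equation}

\emph{Step 1: the longitudinal momentum.} We construct the analogues of $x$ and $-ih\partial_y$ in \eqref{e:flat}. Take a hypersurface of $T^*M$ containing $\Gamma$ and transverse to $v$. Solve $vk+2(\tr c)k=0$, with $k=-1/b_1$ on this hypersurface. By \eqref{e:weights}, the admissible function $v\Phi_{k,2}$ vanishes on $\Sigma$. An admissible function $\sum a_ip_i$ satisfies $a_ib=0$ on $\Sigma$, so $v\Phi_{k,2}$ vanishes there to second order. The same is true of the solution $e_1$ of $ve_1=-v\Phi_{k,2}$ which is zero on the hypersurface.

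Cut off $k$ and $e_1$ outside a neighborhood of $\Gamma$, and set $e:=\Phi_{k,2}+e_1$. This function is admissible everywhere. It satisfies $\{\Phi,e\}=0$ on a neighborhood $\Omega$ of $\Gamma$, on which we may assume that $\Phi$ is admissible. By \eqref{e:correctors},
\begin{equation}\label{e:e}
e=p_2+\tfrac12kb^2+\sum_ia_i'p_i,\qquad a_i'|_\Gamma=0 .
\end{equation}
Define
$$
\eta:=\widehat e,\qquad r:=(\eta+i)^{-1},\qquad x:=\Op(-kb).
$$

\emph{Step 2: enlarging the calculus.} We have $[\eta,\Ps]\subset h\Ps$ and $[\eta,Y_j]\in h(\Ps+\sum\Ps Y_i)$. The operator $r=-i+i\eta r$ has a finite norm $C_l(r)$ for $\|\cdot\|_l$. The identity $Y_Jr=rY_J-r[Y_J,\eta]r$ gives $C_l(r)\lesssim1+hC_l(r)$, so these norms are uniformly bounded for small $h$.

We now allow $r$ and $r^*$ as factors of order zero in $\B^d$. Note that $\eta r=1-ir\in\B^0$. The operators $r$, $r^*$ and the elements of $\Ps$ are slow in the enlarged algebra. Lemma \ref{l:calculus} remains valid for multiples of $\Phi$ on $\Omega$, because $\{\Phi,e\}=0$ there. Hence so does Proposition \ref{p:criterion}.

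We claim that
\begin{equation}\label{e:slow}
r^*xW\text{ is slow for every }W\in\B^0.
\end{equation}
On $\Sigma$, the symbol $kb\{q_i,q_j\}$ is a smooth multiple of $kb^2=2e$. So $x[Y_i,Y_j]\in h(\B^1+\eta\Ps)$, and $r^*x[Y_i,Y_j]\in h\B^1$. Let $W'\in\B^d$. Modulo $h\B^d$, the commutator $[W,W']$ is a sum of products of order at most $d$, each containing a factor $[Y_i,Y_j]$, counted with order two. Since $r^*x$ is slow, we may move it next to that factor. This proves \eqref{e:slow}.

\emph{Step 3: waves without transverse energy.} Let $\mathcal A$ be the algebra generated by $\Ps$, the $Y_j$, $r$ and $r^*$. Let $\J$ be its two-sided ideal generated by $h$, $\xi$, $w^2-1$, the $\Op(a)$ with $a|_\Gamma=0$, and the elements vanishing near $\Gamma$. The quotient $\mathcal A/\J$ is commutative. We claim that, for $J\in\J$ and any test sequence on $\Gamma$,
\begin{equation}\label{e:ideal}
\|Ju_\nu\|\leq C_J\|\xi u_\nu\|^{1/8}+o(1).
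\end{equation}
Terms which are multiples of $h$, or contain $\Op(a)$ with $a|_\Gamma=0$, or vanish near $\Gamma$, contribute $o(1)$. We compute modulo such terms, and may thus express the $Y_j$ through $\xi$ and $w$. Put
$$
\xi_1:=i[\xi,w]=h\widehat b,\qquad\xi_2:=i[\xi,\xi_1]=h^2\widehat{b_1}.
$$
Since $b_1\neq0$ on $\Gamma$, every $h^2\widehat a$ with $a$ supported near $\Gamma$ lies in $\Ps\xi_2$. By \eqref{e:rules}, $\xi_2$ therefore commutes with $\xi$ and $w$, and $[w,\xi_1]\in\Ps\xi_2$. In particular
$$
\xi_2^2=i[\xi,\xi_1\xi_2],\qquad\xi_1^2=i[\xi,w\xi_1]-w\xi_2 .
$$
With $\epsilon=\|\xi u_\nu\|$, these identities give $\|\xi_2u_\nu\|\lesssim\epsilon^{1/2}+o(1)$ and $\|\xi_1u_\nu\|\lesssim\epsilon^{1/4}+o(1)$.

Moving $\xi$ to the right, we write any product containing it as a sum of terms $WX$ with $W\in\mathcal A$ and $X\in\{\xi,\xi_1,\xi_2\}$. For these, $\|WXu_\nu\|^2=\langle Xu_\nu,W^*WXu_\nu\rangle\lesssim\|Xu_\nu\|$. A factor $w^2-1$ can be moved to the right modulo products containing $\xi$, and $(w^2-1)u_\nu=-\xi^2u_\nu+o(1)$ in every norm by \eqref{e:squares}. This proves \eqref{e:ideal}.

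\emph{Step 4: the observable.} Extend the arc length to a function $y$ near $\Gamma$, with values in $\R/L\mathbb Z$ and $y(\rho)=0$. Since $I\cap L\mathbb Z=\emptyset$, there is a real $\psi\in\mathcal C^\infty(\R/L\mathbb Z)$ equal to one near $0$ and to zero near $\pm I$. Put
$$
\varphi_\pm:=\tfrac12\big(\psi(y-t\tau)\pm\psi(y+t\tau)\big),\qquad\text{so that}\quad\partial_\tau\varphi_\pm=-t\varphi_\mp'.
$$
We use the same letters for the operators $\Op(\chi_1\varphi_\pm)$ and $\Op(\chi_1\varphi_\pm')$. Define
\begin{align*}
\Psi_1&:=\varphi_++\varphi_-(r+r^*),\\
\Psi_2&:=r^*x\,\xi\,w\,r(w-\eta)\,(w\varphi_+'-\varphi_-'),\\
Z(\tau)&:=\re\big(\Psi_1+2\Psi_2R^2\big)-1+\tau .
\end{align*}
By \eqref{e:slow}, $Z(\tau)$ is slow. Properties (2) and (3) of Proposition \ref{p:criterion} follow from the choice of $\psi$ and from \eqref{e:pseudolocal}.

We compute the derivatives modulo $\J$. For the admissible function $e$, Lemma \ref{l:arc} applies with $\kappa=0$ and $m=1$, so that $c_{22}=0$ on $\Gamma$. Hence $\dot\eta\in\J$ and $\dot r\in\J$. Also $\dot\varphi_\pm=w\varphi_\pm'$ modulo $\J$. Therefore
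\begin{equation}\label{e:psi1}
t\dot\Psi_1+\partial_\tau\Psi_1=t\Theta\mod\J,\qquad\Theta:=\big(1-w(r+r^*)\big)(w\varphi_+'-\varphi_-').
\end{equation}

For $\Psi_2$, \eqref{e:rules} and \eqref{e:squares} give, near $\Gamma$,
$$
\frac i{2h}[h^2\Delta,\xi]\in-\tfrac12(w\widehat b+\widehat bw)+\mathcal A,\qquad\frac i{2h}[h^2\Delta,w]\in\tfrac12(\xi\widehat b+\widehat b\xi)+\mathcal A .
$$
Apply the Leibniz rule. In each term containing $\widehat b$, move $r^*x$ next to $\widehat b$. The error contains the factor $h\widehat b$, so it lies in $\J$. By \eqref{e:e}, $r^*x\widehat b$ belongs to $\mathcal A$ and equals $2r^*(w-\eta)$ modulo $\J$. The terms in which the factor $\xi$ is not differentiated lie in $\J$, and so does $x$. Thus
$$
\dot\Psi_2=-2\,r^*(w-\eta)\,r(w-\eta)\,(w\varphi_+'-\varphi_-')\mod\J .
$$
Now $r^*r=(1+\eta^2)^{-1}$ and $r+r^*=2\eta(1+\eta^2)^{-1}$. As $w^2=1$ in $\mathcal A/\J$, we have $r^*(w-\eta)\,r(w-\eta)=1-w(r+r^*)$ there. Since $\partial_\tau\Psi_2\in\J$, we obtain
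\begin{equation}\label{e:psi2}
t\dot\Psi_2+\partial_\tau\Psi_2=-2t\Theta\mod\J .
\end{equation}

The operator $R$ commutes with $\Delta$, and $2R^2u_\nu=\frac12u_\nu+o(1)$ in every norm. So the terms $\Theta$ coming from \eqref{e:psi1} and \eqref{e:psi2} cancel. Take $A=K\widehat\Phi+Z$. By \eqref{e:virial}, \eqref{e:semi} and \eqref{e:ideal},
$$
\big\langle(t\dot A+\partial_\tau A)u_\nu,u_\nu\big\rangle\geq1+\tfrac12Kt\|\xi u_\nu\|^2-C\|\xi u_\nu\|^{1/8}-o(1),
$$
with $C$ independent of $K$, $t\in I$ and $\tau$. For $K$ large, the right-hand side is at least $\frac12-o(1)$. Proposition \ref{p:criterion} concludes the proof.
\end{proof}

\section{The wave trace}\label{s:proof}

\begin{proof}[Proof of Theorem \ref{t:poisson}]
Since $\mathcal W(-t)=\overline{\mathcal W(t)}$, it is enough to consider $t_0>0$. Assume that $t_0\notin\La$. Fix a Riemannian metric on $M$, with Laplacian $\Delta_0\geq0$. By Corollary \ref{c:open} and Proposition \ref{p:closed}, the compact set $\Sigma\cap\{\frac12\leq|\rho|\leq2\}$ is covered by finitely many open sets $O$ on which \eqref{e:negligible} holds. We may use a common $\varepsilon<1$ and a common interval $I$ around $t_0$. Fix $f\in\mathcal C_c^\infty(-\varepsilon,\varepsilon)$ equal to one near $0$.

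Let $\varphi\in\mathcal C_c^\infty(I)$ and $S_\lambda:=\mathcal F\varphi(\sqrt\Delta-\lambda)$, so that $\langle\mathcal W,\varphi e^{i\lambda t}\rangle=\Tr S_\lambda$. This decays rapidly as $\lambda\to-\infty$. Let $\lambda=1/h\to+\infty$. Then $S_\lambda=S_\lambda f(P)+\mathcal O(h^\infty)$ in trace norm. On the range of $f(P)$ we have $h\sqrt\Delta-1=\kappa(P)$, where $\kappa$ is smooth, $\kappa(0)=0$ and $\kappa'(0)=1$. The Taylor coefficients in $h$ of $\mathcal F\varphi(\kappa(h\sigma)/h)$ are Fourier transforms of functions supported in $\supp\varphi$. By Borel summation there is $\varphi_h=\varphi+\mathcal O(h)$, supported in $\supp\varphi$, such that in trace norm
\begin{equation}\label{e:conversion}
S_\lambda=\int\varphi_h(t)\,e^{-itP/h}f(P)\,dt+\mathcal O(h^\infty).
\end{equation}

\emph{High frequencies.} Let $\chi_0\in\mathcal C_c^\infty(-4,4)$ equal one on $[-1,1]$, and set $Q:=\chi_0(\varepsilon_0^2h^2\Delta_0)$ with $\varepsilon_0\leq\varepsilon$ small. We claim that
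\begin{equation}\label{e:high}
\Tr\big(S_\lambda(1-Q)\big)=\mathcal O(h^\infty).
\end{equation}
Write $1-Q$ as a tail plus the sum of the operators $\chi_0(\hbar^2\Delta_0)-\chi_0(4\hbar^2\Delta_0)$, over the $\mathcal O(|\log h|)$ values $\hbar=2^{-j}\varepsilon_0h\geq h^5$ with $j\geq1$.

Brackets of length at most four span $TM$. So, by \cite{RS}, a normalized eigenfunction with $h\lambda_j\lesssim1$ has $H^l$ norm $\mathcal O(h^{-4l})$. The tail is therefore $\mathcal O(h^\infty)$ on the range of $f(P)$.

Each dyadic term is, modulo a negligible operator, a finite sum of operators $\Op(a)$, where $a$ is supported either in one of the sets $O$ or in a fixed compact set on which $H>0$. In the first case we use \eqref{e:negligible} and \eqref{e:conversion}. In the second, $\hbar^2(\Delta-\lambda_j^2)$ is uniformly elliptic on $\supp a$, since $\hbar\lambda_j\lesssim\varepsilon_0$ for the relevant eigenvalues. Hence $f(P)\Op(a)=\mathcal O(h^\infty)$ in trace norm. This proves \eqref{e:high}.

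\emph{Bounded frequencies.} The term $\Tr(S_\lambda Q)$ belongs to the usual semiclassical theory, because $Q$ is a compactly microlocalized $h$-pseudodifferential operator. Let $P_1=\frac12(h^2\Delta-1)$. As for \eqref{e:conversion},
$$
\Tr(S_\lambda Q)=\int\tilde\varphi_h(t)\Tr\big(e^{-itP_1/h}Q\big)\,dt+\mathcal O(h^\infty),
$$
with $\tilde\varphi_h=\varphi+\mathcal O(h)$ supported in $\supp\varphi$. The flow of $H/2$ is complete, so in bounded time the microsupport of $Q$ sweeps out a compact set. We may modify $P_1$ outside a neighborhood of this set to make it elliptic at infinity. By Egorov's theorem for the modified operator and Duhamel's formula, this changes $e^{-itP_1/h}Q$ by $\mathcal O(h^\infty)$. Thus $e^{-itP_1/h}Q$ is a semiclassical Fourier integral operator associated with the flow of $H/2$.

We apply the semiclassical trace formula \cite{Mei,PU}. It states that, modulo $\mathcal O(h^\infty)$, the only contributions come from the closed orbits in $H^{-1}(1)$ which meet the microsupport of $Q$ and have a period in $\supp\varphi$. The periods of the orbits meeting this compact set form a closed set. So if $t_0\notin\Ln$ and $\supp\varphi$ is close enough to $t_0$, then $\Tr(S_\lambda Q)=\mathcal O(h^\infty)$. Together with \eqref{e:high}, this shows that $\mathcal W$ is smooth near $t_0$.
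\end{proof}

\begin{proof}[Proof of Theorem \ref{t:trace}]
We first show that the closed orbits in $H^{-1}(1)$ of period at most $\ell$ stay in a compact set. Otherwise there are such orbits $\rho_\nu(t)$ with $R_\nu=|\rho_\nu(0)|\to\infty$. The curves $\tilde\rho_\nu=\rho_\nu/R_\nu$ have velocity $\sum u_i\vec p_i$, where $u_i=R_\nu p_i(\tilde\rho_\nu)$ and $|u|=1$. A subsequence converges uniformly on $[0,\ell]$ to an abnormal path issued from some $\rho\in\Sigma$. With $\Phi$ given by Proposition \ref{p:expanding}, we get for large $\nu$
$$
R_\nu\frac d{dt}\Phi(\tilde\rho_\nu)=\sum_{i,j}c_{ij}u_iu_j>0,
$$
which contradicts periodicity.

It follows that $\Ln$ is closed in $\R$. Under the non-degeneracy assumption, it also follows that $T$ is isolated in $\Ln$ and is the period of finitely many orbits. The statement on the singular support is Theorem \ref{t:poisson}.

Choose $\varepsilon_0$ so small that $Q=1$ microlocally near these orbits. The operator $P_1$ has zero subprincipal symbol, and the action of each orbit is $\oint\theta=T$. By \cite{DG,Mei,PU}, a non-degenerate orbit contributes
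$$
\varphi(T)\,e^{iT/h}\,i^{m_\gamma}\,T_\gamma^\sharp\,|\det(I-\Pi_\gamma)|^{-1/2}+\mathcal O(h)
$$
to $\Tr(S_\lambda Q)$. We conclude by \eqref{e:high}.
\end{proof}

\appendix

\section{Generic plane fields and metrics}\label{a:generic}

\begin{proof}[Proof of Theorem \ref{t:generic}]
By Thom's transversality theorem, the plane fields for which $\alpha\wedge d\alpha$ vanishes transversally and $\alpha|_{T\mathscr S}$ has non-degenerate zeros form an open dense set; see \cite{Ma,Zh}. Fix a Riemannian metric on $M$. For $l\geq1$, consider the leaves of length at most $l$ which stay at distance at least $1/l$ from the foci. Let $\mathcal U_l$ be the set of plane fields as above for which none of these leaves is a saddle connection, and the closed ones among them are hyperbolic.

When the plane field varies, a limit of such saddle connections contains a saddle connection. A limit of such non-hyperbolic closed leaves is a non-hyperbolic closed leaf, or contains a saddle connection. Hence $\mathcal U_l$ is open.

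The proof of the Kupka--Smale theorem \cite[Ch.~3]{PdM} breaks the saddle connections and makes the closed leaves hyperbolic by arbitrarily small perturbations of the line field, supported in flow boxes. Each such perturbation is induced by a perturbation of $\D$. Indeed, near a point of $\mathscr S$ which is not a tangency point, $\D=\ker(dz-x^2dy)$ in suitable coordinates \cite{Ma}. Replace it by
$$
\ker\big(dz-(x^2+\chi(x)a(y,z))\,dy\big),
$$
where $\chi$ is a cut-off equal to one near $0$, and $a$ is small and compactly supported. The Martinet surface is unchanged, and the line field becomes $dz=a\,dy$. So $\mathcal U_l$ is dense.

A plane field in $\bigcap_l\mathcal U_l$ satisfies (B), and all its closed leaves are hyperbolic. By Lemma \ref{l:tame}, it has no closed abnormal extremal.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:inaudible}]
The symbol associated with $e^{sf}g$ is $H_s=e^{-sf}H$, and $\gamma$ has length $L$ for every $s$. Since $f$ vanishes to second order on $\gamma$, no normal geodesic of $H_s$ is contained in $\gamma$. By Theorem \ref{t:trace}, it suffices to show that a given $\ell>0$ is a normal period only for a null set of values of $s$.

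Closed normal geodesics of length $\ell$, parametrized by $\R/\mathbb Z$, are the critical points of the action $\oint\theta-\frac12\int H_s\,dt$ with critical value $\ell^2/2$. Near any of them, a generating function reduces the action to a smooth function $\mathcal S(s,\omega)$ of $s$ and finitely many variables $\omega$. At the critical point, $\partial_s\mathcal S=\frac12\int fH_s\,dt>0$. So $\{\mathcal S=\ell^2/2\}$ is locally a graph $s=\sigma(\omega)$, and the values of $s$ to be excluded are critical values of $\sigma$. Sard's theorem and a countable covering conclude the proof.
\end{proof}

\end{document}
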